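\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{\bfseries\Large Calibrated polyhedra and infinite density\\ for anisotropic stationary integral varifolds in $\R^3$}
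\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth, even, uniformly convex integrands on $\R^3$ which admit a stationary
integral $2$-varifold with infinite density at a point: the mass of the ball of radius $r$ is
comparable to $r^{2-\eps}$. Such integrands are dense in the $C^\infty$ topology, so they can be
taken arbitrarily close to the area. The varifold is polyhedral away from the point, and its
energy, counted with multiplicity, cannot be lowered by any compactly supported Lipschitz
deformation. This gives a negative answer to the question of upper density bounds for
anisotropic stationary integral varifolds. If real multiplicities $\theta\geq1$ are allowed,
the construction works for an open and dense set of integrands, and the points of infinite
density can form any compact set of sufficiently small Minkowski dimension.
\end{abstract}

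\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cE$ be the set of even, positive, $1$-homogeneous functions
$F\in C^\infty(\R^3\setminus\{0\})$ such that $D^2F(\nu)$ is positive definite on $\nu^\perp$,
with the topology of $C^\infty(\Sp)$. We write $\gamma=\nabla F$, with the convention
$\gamma(0)=0$. A rectifiable $2$-varifold $V$ in the unit ball $B_1\subset\R^3$, carried by a
set $S$ with unit normal $\nu$ and multiplicity $\theta$, has mass measure
$\|V\|=\theta\,\Ha^2\llcorner S$ and energy
\begin{equation*}
\mathbf F(V)=\int F(\nu)\,d\|V\| .
\end{equation*}
It is \emph{integral} if $\theta$ is integer valued, and \emph{$F$-stationary} if
\begin{equation}
\label{eq:stationary}
\int\big(F(\nu)\operatorname{div}g-\nu\cdot Dg\,\gamma(\nu)\big)\,d\|V\|=0
\qquad\mbox{for every }g\in C_c^1(B_1;\R^3).
\end{equation}
We call it \emph{$F$-minimizing} if it has finite mass and $\mathbf F(\Phi_\#V)\geq\mathbf F(V)$
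for every Lipschitz map $\Phi:B_1\to B_1$ equal to the identity outside a compact subset of
$B_1$. Here $\Phi_\#V$ is the varifold image, which counts multiplicities. Taking
$\Phi=\mathrm{id}+tg$, one sees that such a varifold is stationary and stable.

In this paper we show that an $F$-stationary integral varifold need not satisfy
\begin{equation}
\label{eq:density}
\limsup_{r\to0}\ \frac{\|V\|(B_r)}{r^2}<\infty ,
\end{equation}
even if it is $F$-minimizing and $F$ is close to the Euclidean norm.

For the area, \eqref{eq:density} follows from the monotonicity formula~\cite{Allard72}.
Allard~\cite{Allard74} proved that an identity of that kind singles out the linear images of the
area integrand; see also Pham~\cite{Pham} for a formula under a sign condition on the norm. The
bound \eqref{eq:density} is much weaker than monotonicity, and it is what one needs in order to
take blow-ups with the natural scaling. It holds for every $F\in\cE$ at $\|V\|$-almost every
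centre, by rectifiability. It holds at every point of a minimizing boundary, by comparison with
a ball, and of a surface with square integrable Euclidean mean curvature, by
Simon~\cite{Simon}. Its absence in general is a recurring obstacle in the anisotropic theory;
see the introductions of De Philippis and De Rosa~\cite{DPDR} and De Rosa and
Resende~\cite{DRR}, and De Rosa~\cite[Section 2.1]{DR}. Rectifiability~\cite{DDG},
Michael--Simon inequalities~\cite{DPP} and Allard-type regularity~\cite{DFT} have been obtained
for classes of integrands without monotonicity. As De Philippis and Pigati~\cite{DPP} point out,
a Michael--Simon inequality gives lower density bounds but not upper ones. We know of no earlier
example of an integral varifold, stationary for some $F\in\cE$, which violates
\eqref{eq:density}.

Our varifolds are made of flat triangles. For three points $x,y,z$ put
\begin{equation*}
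\gamma_{xyz}=\gamma\big((y-x)\times(z-x)\big).
\end{equation*}
A \emph{polyhedral varifold} in an open set $\Omega$ is a locally finite family of nondegenerate
triangles $T\subset\Omega$ with weights $\theta_t>0$, where $t=\{x,y,z\}$ is the set of vertices
of $T$. The triangles may cross each other. We say that the family is \emph{balanced} for $F$ if
\begin{equation}
\label{eq:balanced}
\sum_z\theta_{xyz}\,\gamma_{xyz}=0\qquad\mbox{for every edge }xy ,
\end{equation}
the sum being over the triangles with that edge. A balanced family is calibrated by the constant
vectors $\gamma_{xyz}$, as in the paired calibrations of Lawlor and Morgan~\cite{LM}.

Write $\nu_t$ for a unit normal of $T$ and $\gamma_t=\gamma(\nu_t)$. Under \eqref{eq:balanced},
the matrix valued measure $\sum_t\theta_t\,\gamma_t\otimes\nu_t\,\Ha^2\llcorner T$ is locally the
derivative of a piecewise constant vector field. The macroscopic counterpart of a balanced family
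is therefore a field $u$ with
\begin{equation*}
Du\in\cK,\qquad
\cK=\mbox{the closed convex cone generated by }\{\gamma(\nu)\otimes\nu:\ \nu\in\Sp\}.
\end{equation*}
For the area, $u$ is the gradient of a convex function, and so it is locally bounded. For a
generic $F$ we find a solution which is homogeneous of degree $-\eps$. This step is short, but it
only describes a diffuse varifold, which has positive mass on every open set and tangent planes
in all directions.

The main work is to replace such a field by triangles for which \eqref{eq:balanced} holds
exactly. We take a fine cloud of points and use \emph{all} the small triangles with vertices in
it, so that there are many more weights than equations. The field $u$ suggests positive trial
weights $\theta^0_t$, and we correct them by duality. The dual variable is a vector
$\alpha(x,y)=-\alpha(y,x)$ on each edge. It enters through
\begin{equation}
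\label{eq:beta-s}
\beta(x,y,z)=\alpha(x,y)+\alpha(y,z)+\alpha(z,x),\qquad
s(x,y,z)=\gamma_{xyz}\cdot\beta(x,y,z).
\end{equation}
The central estimate, Proposition~\ref{prop:rigidity}, says that for generic $F$ the single
component $s$ controls the whole vector $\beta$ in $\ell^1$, uniformly in the mesh. Since $Du$
has no curl, $\sum\theta^0_ts(t)$ is small compared with the norm of $\beta$, hence with that of
$s$. The Hahn--Banach theorem then provides a correction which is small relative to every single
weight. In the self-similar case only finitely many normals occur, and a last perturbation of $F$
makes the weights integers.

Polyhedral surfaces with approximately prescribed distribution of tangent planes were constructed
by Burago and Ivanov~\cite{BI} and by De Rosa, Lei and Young~\cite{DLY}. Their constraint is on
the boundary, whereas ours is stationarity. For the area, Colding and
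Minicozzi~\cite[Section 7]{CM} use junctions at which the number of sheets changes to build
stationary integral varifolds with more than quadratic growth at infinity. In the estimates we
use Whitney forms~\cite{Whitney}, and the averaging over cone points which is familiar from the
theory of coboundary expansion~\cite{LinialMeshulam}.

\subsection{Balanced polyhedra with prescribed macroscopic behaviour}

For an open set $\Omega\subsetneq\R^3$ and $p\in\Omega$ we put
\begin{equation*}
\ell(p)=\dist(p,\R^3\setminus\Omega),\qquad B^p=B_{\ell(p)/2}(p).
\end{equation*}
The set $\cG\subset\cE$ in the next statement is defined in Section~\ref{sec:generic}, where we
show that it is open and dense.

\begin{thmletter}[Polyhedral realization]
\label{thm:realization}
Let $F\in\cG$ and let $u\in C^2(\Omega;\R^3)$. Suppose that $Du$ never vanishes and that
\begin{equation}
\label{eq:hyp-u}
\frac{Du}{|Du|}\ \mbox{stays in a compact subset of }\inte\cK,\qquad
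\sup_\Omega\frac{\ell\,|D^2u|}{|Du|}<\infty .
\end{equation}
Then for all small $\rho>0$ there are balanced polyhedral varifolds $V_\rho$ in $\Omega$ with the
following properties.
\begin{enumerate}
\item[(i)] As $\rho\to0$, $\ \sum_t\theta_t\,\gamma_t\otimes\nu_t\,\Ha^2\llcorner T\rightharpoonup Du\,dx$
as Radon measures in $\Omega$.
\item[(ii)] For each $\rho$ there is $C$ such that every ball $B^p$ meets at most $C$ triangles.
These have diameter at most $\ell(p)/100$ and satisfy
\begin{equation*}
C^{-1}\leq\frac{\theta_t}{\ell(p)|Du(p)|}\leq C .
\end{equation*}
Moreover $\|V_\rho\|(B^p)\geq C^{-1}\ell(p)^3|Du(p)|$.
\end{enumerate}
\end{thmletter}

\subsection{Failure of upper density bounds}

Our main result is the following.

\begin{thmletter}[Integral varifolds with infinite density]
\label{thm:integral}
Every nonempty open subset of $\cE$ contains an integrand $F$ for which there are $\eps>0$,
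$C\geq1$ and an $F$-minimizing, hence $F$-stationary, integral $2$-varifold $V$ in $B_1$ with
\begin{equation*}
C^{-1}r^{2-\eps}\ \leq\ \|V\|(B_r)\ \leq\ C\,r^{2-\eps}\qquad\mbox{for }0<r\leq1 .
\end{equation*}
Away from the origin, $V$ is a locally finite sum of flat triangles.
\end{thmletter}

In particular, for these integrands no quantity comparable to $r^{-2}\|V\|(B_r)$ can be monotone,
or monotone up to a constant factor, on all stationary integral varifolds. If the multiplicity is
only required to be at least one, the phenomenon is generic and can occur on sets of positive
dimension.

\begin{thmletter}[Prescribing the set of infinite density]
\label{thm:sets}
For every $F\in\cG$ there is $\eps>0$ with the following property. If $Z\subset B_1$ is a
nonempty compact set of upper Minkowski dimension less than $\eps$, there is an $F$-minimizing
rectifiable varifold $V$ in $B_1$, with multiplicity $\theta\geq1$, such that
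\begin{equation*}
\lim_{r\to0}\frac{\|V\|(B_r(y))}{r^2}=\infty\qquad\mbox{for every }y\in Z .
\end{equation*}
Away from $Z$, the varifold is a locally finite sum of flat triangles, and so has finite density.
\end{thmletter}

\begin{rem}
Theorem~\ref{thm:integral} also gives examples in $\R^n$, $n>3$. Take $F$ close to the Euclidean
norm and a smooth function $\chi$ equal to $0$ near $0$ and to $1$ near $1$. Then
\begin{equation*}
F_n(\xi,\eta)=|(\xi,\eta)|+\chi\Big(\frac{|\xi|}{|(\xi,\eta)|}\Big)\big(F(\xi)-|\xi|\big),
\qquad(\xi,\eta)\in\R^3\times\R^{n-3},
\end{equation*}
is close to the Euclidean norm, and $\nabla F_n(\xi,0)=(\gamma(\xi),0)$. By \eqref{eq:stationary}
and Fubini's theorem, $V\times\R^{n-3}$ is an $F_n$-stationary integral varifold of codimension
one. Its density is infinite along $\{0\}\times\R^{n-3}$.
\end{rem}

\subsubsection*{Related questions}
\begin{enumerate}
\item[1)] The varifold of Theorem~\ref{thm:integral} has junctions, and its multiplicity is
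unbounded near the origin. We do not know whether \eqref{eq:density} can fail with multiplicity
one, or for a surface which is smooth away from the origin.
\item[2)] We obtain integer multiplicities for a dense set of integrands. Do they occur for every
$F\in\cG$? This would presumably require curved faces.
\item[3)] Our $\eps$ comes from a perturbation argument. What is the largest possible $\eps$ for
a given $F$, and how large can the set of points of infinite density be?
\end{enumerate}

\section{Two generic conditions on the integrand}
\label{sec:generic}

A \emph{cochain} is an antisymmetric $\R^3$-valued function $\alpha$ of pairs of points. We
always denote by $\beta$ and $s$ the functions attached to it by \eqref{eq:beta-s}, and we also
write $\beta=\delta\alpha$. Both $\beta$ and $\gamma_{xyz}$ are alternating, so $s$ is symmetric.
All three vanish when two points coincide. Whenever the terms are defined,
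\begin{equation}
\label{eq:cone}
\beta(x,y,z)=\beta(x,y,v)+\beta(y,z,v)+\beta(z,x,v),
\end{equation}
and consequently
\begin{equation}
\label{eq:apex}
|\beta(x,y,v)-\beta(x,y,v')|\leq|\beta(x,v,v')|+|\beta(y,v,v')| .
\end{equation}

We define $\cG$ as the set of $F\in\cE$ which satisfy the following two conditions.
\begin{enumerate}
\item[(G1)] If $e\in\Sp$ and $M$ is a $3\times3$ matrix with $Me=0$ and
$\gamma(\nu)\cdot M\nu=0$ for all $\nu\perp e$, then $M=0$.
\item[(G2)] There is a finite set $Q=\{q_0=0,q_1,\dots,q_n\}$, with no three points collinear,
such that
\begin{enumerate}
\item[(a)] every cochain on $Q$ with $s\equiv0$ has $\beta\equiv0$;
\item[(b)] for every $e\in\Sp$, the vectors $\gamma(e\times q_j)$ span $\R^3$.
\end{enumerate}
\end{enumerate}
Applying (G1) to $M=b\otimes f$, with $b\in\R^3$ and $0\neq f\perp e$, we see that
\begin{equation}
\label{eq:span}
\{\gamma(\nu):\ \nu\perp e\}\ \mbox{spans }\R^3\qquad\mbox{for every }e\in\Sp .
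\end{equation}
For the area this set is a great circle, so the area does not belong to $\cG$.

\begin{lemma}[Genericity]
\label{lem:generic}
The set $\cG$ is open and dense in $\cE$.
\end{lemma}

\begin{proof}
\emph{Step 1: openness.} Failure of (G1) is a closed condition, because the pairs $(e,M)$ with
$|M|=1$ form a compact set. Condition (a) says that the linear map $\beta\mapsto s$ is injective
on the finite dimensional space of all $\delta\alpha$, so it is open in $(F,Q)$. In (b), three
vectors which are independent for a given $(F,Q,e)$ have $e\times q_j\neq0$, and remain
independent nearby. By compactness of $\Sp$, (b) is open in $(F,Q)$ too.

\emph{Step 2: prescribing $\gamma$ at finitely many normals.} Let $\mathcal P_k$ be the space of
functions $|\nu|^{1-2k}P(\nu)$, with $P$ a homogeneous polynomial of degree $2k$. They are even
and $1$-homogeneous. If $\nu_1,\dots,\nu_k\in\Sp$ are pairwise non-parallel, then
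\begin{equation}
\label{eq:interpolation}
\mathcal P_k\ni G\longmapsto\big(\nabla G(\nu_1),\dots,\nabla G(\nu_k)\big)\in(\R^3)^k
\quad\mbox{is onto.}
\end{equation}
Indeed, take $P=(\nu\cdot b)(\nu\cdot\nu_i)\prod_{j\neq i}|\nu\times\nu_j|^2$. Then
$\nabla G(\nu_j)=0$ for $j\neq i$. Also $G=(\nu\cdot b)\,g$, with $g$ homogeneous of degree $0$
and $g(\nu_i)\neq0$. Hence $\nabla G(\nu_i)=g(\nu_i)b+(\nu_i\cdot b)\nabla g(\nu_i)$, which is an
invertible function of $b$ since $\nabla g(\nu_i)\perp\nu_i$.

\emph{Step 3: density of \textup{(G1)}.} Let $\mathcal M$ be the manifold of pairs consisting of
an orthonormal frame $(e,f_1,f_2)$ and a matrix $M$ with $Me=0$ and $|M|=1$. Its dimension is
$3+5=8$. Put
\begin{equation*}
\nu_i=\cos(i\pi/10)f_1+\sin(i\pi/10)f_2,\qquad i=1,\dots,10 .
\end{equation*}
At most one of the vectors $M\nu_i$ vanishes. Thus $\mathcal M$ is covered by the ten open sets
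$\mathcal M_j=\{M\nu_i\neq0\mbox{ for all }i\neq j\}$. Fix $F\in\cE$. By
\eqref{eq:interpolation}, the map
\begin{equation*}
\mathcal P_{10}\times\mathcal M_j\to\R^9,\qquad
(G,e,f_1,f_2,M)\longmapsto\big(\nabla(F+G)(\nu_i)\cdot M\nu_i\big)_{i\neq j},
\end{equation*}
is a submersion. Its zero set has dimension $\dim\mathcal P_{10}-1$, so it projects to a null set
in $\mathcal P_{10}$. Hence $F+G$ satisfies (G1) for almost every small $G$.

\emph{Step 4: density of \textup{(G2)}.} Let $F$ satisfy (G1). By \eqref{eq:span} and
compactness, some finite set $Q$ satisfies (b). Adding points and moving them slightly, we may
assume that $n$ is as large as we wish, that no three points are collinear, and that the
triangles of $Q$ have pairwise non-parallel normals.

Colour these triangles independently and uniformly at random with the colours $1,2,3$. Given a
triangle $xyz$ and a colour $k$, the probability that there is no further vertex $v$ for which
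$xyv$, $yzv$, $zxv$ all have colour $k$ is $(26/27)^{n-2}$. For large $n$ we have
$3\binom{n+1}3(26/27)^{n-2}<1$. So there is a colouring in which such a $v$ exists for every
triangle and every colour.

Orient the triangles arbitrarily. For a family of vectors $(g_t)$, consider the linear map
$\beta\mapsto(g_t\cdot\beta(t))_t$ on the space of all $\delta\alpha$. Choose first for $g_t$ the
$k$-th coordinate vector, where $k$ is the colour of $t$. If $\beta$ is in the kernel, its $k$-th
component vanishes on the triangles of colour $k$, and then on all triangles by \eqref{eq:cone}.
So the map is injective for one choice of $(g_t)$. Some maximal minor is therefore a nonzero
polynomial in $(g_t)$, and the map is injective for a dense set of choices. By
\eqref{eq:interpolation}, an arbitrarily small perturbation of $F$ moves $(\gamma_t)$ into this
set. This gives (a), and (G1) and (b) persist by Step 1.
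\end{proof}

From now on $F\in\cG$ is fixed. Condition (G2) is invariant under dilations of $Q$, so we take
$Q\subset B_{1/4}$. By Step 1 there are $\tau\in(0,\frac1{100})$ and $C$ such that the following
holds whenever $|x_j-q_j|\leq2\tau$ for $j=0,\dots,n$. The points $x_j$ are distinct, and
\begin{align}
\max|\beta|&\leq C\max|s|&&\mbox{for all cochains on }\{x_0,\dots,x_n\},\label{eq:Qa}\\
|b|&\leq C\max_{j\geq1}|\gamma(e\times x_j)\cdot b|&&\mbox{for all }e\in\Sp,\ b\in\R^3 .\label{eq:Qb}
\end{align}

\section{An unbounded solution of $Du\in\cK$}
\label{sec:field}

Since $\tr(\gamma(\nu)\otimes\nu)=F(\nu)>0$, there is $c>0$ such that
\begin{equation}
\label{eq:trace}
\tr N\geq c\,|N|\qquad\mbox{for every }N\in\cK .
\end{equation}

\begin{lemma}[The homogeneous field]
\label{lem:field}
For all sufficiently small $\eps>0$, the field
\begin{equation*}
u_\eps(x)=|x|^{-\eps}\int_{\Sp\cap\{\nu\cdot x>0\}}\gamma(\nu)\,d\Ha^2(\nu)
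\end{equation*}
is smooth in $\R^3\setminus\{0\}$ and satisfies $Du_\eps\in\inte\cK$ there.
\end{lemma}

\begin{proof}
Locally the hemisphere is the image of a fixed one under a rotation which depends smoothly on
$x$, so $u_\eps$ is smooth. By homogeneity and compactness, it suffices to prove that
$Du_0(e)\in\inte\cK$ for $e\in\Sp$. Differentiating the domain of integration gives
\begin{equation*}
Du_0(e)=\int_{\Sp\cap e^\perp}\gamma(\nu)\otimes\nu\,d\Ha^1(\nu)\ \in\cK .
\end{equation*}
Suppose that this is not an interior point. Then there is $M\neq0$ with $M:Du_0(e)=0$ and
$\gamma(\nu)\cdot M\nu\geq0$ for all $\nu$. Hence $\gamma(\nu)\cdot M\nu=0$ on $e^\perp$. Put
$b=Me$. Condition (G1), applied to $M-b\otimes e$, gives $M=b\otimes e$. So
$(b\cdot\gamma(\nu))(e\cdot\nu)\geq0$ for all $\nu$, and by continuity $b\cdot\gamma=0$ on
$e^\perp$. By \eqref{eq:span}, $b=0$, a contradiction.
\end{proof}

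\section{The complex of small triangles and the trial weights}
\label{sec:complex}

In Sections~\ref{sec:complex}--\ref{sec:proofA}, $\Omega$ and $u$ are as in
Theorem~\ref{thm:realization}, and $\rho>0$ is small. Unless stated otherwise, constants do not
depend on $\rho$. The symbol $o(1)$ denotes a quantity which tends to $0$ with $\rho$, uniformly
over $\Omega$. We put
\begin{equation*}
h=\rho\,\ell,\qquad w=\ell\,|Du|,\qquad N=\frac{Du}{|Du|}.
\end{equation*}
The function $\ell$ is $1$-Lipschitz. Together with \eqref{eq:hyp-u} this gives
\begin{equation}
\label{eq:slow}
\frac{h(x)}{h(p)}=1+o(1),\quad\frac{w(x)}{w(p)}=1+o(1),\quad N(x)=N(p)+o(1)
\qquad\mbox{if }|x-p|\leq10\,h(p).
\end{equation}

Decompose $\Omega$ into the maximal dyadic cubes $I$ with
$\diam I\leq\rho^2\dist(I,\R^3\setminus\Omega)$. Their diameters are comparable to $\rho h$.
Choose a point $x$ in the interior of each cube, call that cube $I_x$, and let $P$ be the set of
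chosen points. We give $x$ the mass
\begin{equation*}
m_x=\frac{|I_x|}{h(x)^3},\qquad\mbox{so that}\qquad C^{-1}\rho^3\leq m_x\leq C\rho^3\leq1 .
\end{equation*}
Two distinct points $x,y\in P$ form an \emph{edge} if $|x-y|<\max\{h(x),h(y)\}$. Three points form
a \emph{triangle} if each two of them form an edge. We choose $P$ so that no triangle is
degenerate. For a vertex, edge or triangle $X\subset P$ we write
\begin{equation*}
m(X)=\prod_{x\in X}m_x,\qquad h_X=\max_Xh,\qquad w_X=w(c_X),
\end{equation*}
where $c_X$ is the barycentre of $X$. We also set $m(\emptyset)=1$.

Let $\mathcal C\subset\inte\cK$ be a compact set containing the values of $N$. There is a
continuous function $A:\mathcal C\times\Sp\to(0,\infty)$, even in $\nu$, such that
\begin{equation}
\label{eq:A}
L=\int_{\Sp}A(L,\nu)\,\gamma(\nu)\otimes\nu\,d\Ha^2(\nu)\qquad\mbox{for every }L\in\mathcal C .
\end{equation}
Indeed, the integrals of $\gamma\otimes\nu$ against positive, even, continuous densities form a
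convex set which is dense in $\cK$, and which therefore contains $\inte\cK$. Each
$L\in\mathcal C$ is interior to a simplex with vertices in $\inte\cK$. Barycentric coordinates
define $A$ near $L$, and a partition of unity defines it on $\mathcal C$.

The \emph{trial weights} and the corresponding measure are
\begin{equation}
\label{eq:trial}
\theta^0_t=m(t)\,w_t\,A\big(N(c_t),\nu_t\big),\qquad
\Sigma=\sum_t\theta_t^0\,\gamma_t\otimes\nu_t\ \Ha^2\llcorner T .
\end{equation}
Sums over $t$ are over unordered triangles.

\begin{lemma}[Riemann sums]
\label{lem:riemann}
Fix $\sigma\in(0,10]$. There are $c,C>0$, depending on $\sigma$, and an absolute constant $c_0>0$
such that the following holds for small $\rho$.
\begin{enumerate}
\item[(i)] For every $p\in\Omega$, $\ c\leq\sum_{|v-p|\leq\sigma h(p)}m_v\leq C$.
\item[(ii)] If $xy$ is an edge with midpoint $p$, then
\begin{equation*}
\sum_{|v-p|\leq\sigma h(p)}m_v\,|\gamma_{xyv}\cdot b|\geq c\,|b|\qquad\mbox{for every }b\in\R^3 .
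\end{equation*}
\item[(iii)] For every edge $xy$,
$\ \big|\sum_z\theta^0_{xyz}\gamma_{xyz}\big|\leq o(1)\,m_xm_y\,w(x)$.
\item[(iv)] If $\psi$ is a matrix field supported in $B_{h(p)}(p)$ with
$|\psi|+h(p)|D\psi|\leq1$, then
\begin{equation*}
\Big|\int\psi:d\Sigma-\frac{c_0}\rho\int\psi:Du\,dx\Big|\leq o(1)\,h(p)^2w(p).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence $\rho\to0$, with arbitrary choices of $p$, $xy$, $\psi$ and of a unit vector
$b$. It is enough to prove each claim along a subsequence, with constants which do not depend on
the sequence. In (iii) let $p$ be the midpoint of $xy$. We use the coordinates $(\cdot-p)/h(p)$.
The cubes then have diameter $O(\rho)$ on bounded sets, so $\sum m_v\delta_v$ converges weakly to
Lebesgue measure. This gives (i). Along a subsequence, $N(p)\to N_\infty$, the direction of $y-x$
tends to some $e$, the points $x,y$ tend to $\mp le$ with $0\leq l\leq\frac12$, the vectors $b$
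converge, and the fields $\psi$ converge uniformly.

The sums below are integrals, against $\sum m_v\delta_v$ or its third power, of uniformly bounded
functions with uniformly bounded supports. By \eqref{eq:slow} these functions converge locally
uniformly outside a closed null set. In (ii) and (iii) this set consists of the axis $\R e$ and
of the boundary of the region of summation. In (iv) it consists of the collinear triples and of
those with a side of length $1$. Hence the sums converge to the corresponding Lebesgue integrals.

In (ii) the limit is $\int_{B_\sigma}|\gamma(e\times v)\cdot b|\,dv$. By \eqref{eq:span} and
compactness, it has a positive lower bound independent of $e$ and $b$.

In (iii), after division by $m_xm_yw(p)$, the limit is
\begin{equation*}
\int_{B_1(le)\cap B_1(-le)}A\Big(N_\infty,\frac{e\times z}{|e\times z|}\Big)\,\gamma(e\times z)\,dz .
\end{equation*}
The rotation by $\pi$ about $\R e$ preserves the domain and changes the sign of the integrand. So
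the integral is zero.

In (iv), the limit of $h(p)^{-2}w(p)^{-1}\int\psi:d\Sigma$ is
\begin{equation*}
\frac16\iiint_{\diam\{x,y,z\}<1}A(N_\infty,\nu_t)\,(\gamma_t\otimes\nu_t):
\Big(\int_T\psi\,d\Ha^2\Big)\,dx\,dy\,dz .
\end{equation*}
Integrating first over the translates of a given triangle replaces $\int_T\psi\,d\Ha^2$ by
$\Ha^2(T)\int_{\R^3}\psi$. The remaining measure on shapes is invariant under rotations, so
$\nu_t$ is uniformly distributed on $\Sp$. By \eqref{eq:A} the limit equals
$c_0\,N_\infty:\int_{\R^3}\psi$, with an absolute constant $c_0>0$. Since $\rho^{-1}Du=wN/h$, the
second term in (iv), divided by $h(p)^2w(p)$, has the same limit.
\end{proof}

\section{One component of $\beta$ controls all three}
\label{sec:rigidity}

From now on, cochains are defined on the edges of $P$ and have finite support. Let $f$ be a
function on triangles whose modulus does not depend on the order of the vertices. We put
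\begin{equation*}
\|f\|=\sum_tm(t)\,w_t\,|f(t)|,\qquad
\cA f(X)=\sum_{t\ \mathrm{near}\ X}m(t\setminus X)\,|f(t)| .
\end{equation*}
Here $X$ is a vertex, an edge or a triangle, and $t$ is \emph{near} $X$ if all its vertices are
within distance $2h_X$ of $X$. We have $m(X)m(t\setminus X)=m(t)m(X\setminus t)$. For fixed $t$,
the sum of $m(X\setminus t)$ over all $X$ such that $t$ is near $X$ is bounded, by
Lemma~\ref{lem:riemann}(i). With \eqref{eq:slow} this gives
\begin{equation}
\label{eq:A-bounded}
\sum_Xm(X)\,w_X\,\cA f(X)\leq C\,\|f\| .
\end{equation}

The operator $\cA$ arises from averaging. Let finitely many auxiliary vertices be chosen
independently, with probabilities proportional to the masses $m_v$, in balls of radius comparable
to $h_X$ which lie within distance $2h_X$ of $X$. By Lemma~\ref{lem:riemann}(i), a given triangle
$t$ has all its vertices among $X$ and the auxiliary points with probability at most
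$C\,m(t\setminus X)$. So the sum of $|f|$ over the triangles formed by these points has average at
most $C\cA f(X)$.

\begin{prop}[Rigidity]
\label{prop:rigidity}
For small $\rho$, every cochain satisfies $\|\beta\|\leq C\|s\|$.
\end{prop}

\begin{proof}
Let $\cT(\sigma)$ be the set of triangles with $\diam t\leq\sigma h_t$, and let $\beta_\sigma$ be
equal to $\beta$ on $\cT(\sigma)$ and to zero elsewhere. Note that $\beta_1=\beta$.

\emph{Step 1: very small triangles.} Let $t=\{x,y,z\}\in\cT(\tau)$, with $\tau$ as in
\eqref{eq:Qa}--\eqref{eq:Qb}. Choose vertices
\begin{equation*}
v_j\in B_{\tau h_t}(x+h_tq_j),\qquad j=1,\dots,n .
\end{equation*}
Since $Q\subset B_{1/4}$, any two of the points $x,y,z,v_1,\dots,v_n$ form an edge. Let $S$ be
the sum of $|s|$ over the triangles formed by these points. We apply \eqref{eq:Qa} three times,
with $x$, $y$ and $z$ in the role of $x_0$, and get
\begin{equation*}
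|\beta(x,v_1,v_j)|+|\beta(y,v_1,v_j)|+|\beta(z,v_1,v_j)|\leq CS\qquad\mbox{for all }j .
\end{equation*}
Put $b=\beta(x,y,v_1)$. By \eqref{eq:apex}, $|\beta(x,y,v_j)-b|\leq CS$, and therefore
\begin{equation*}
|\gamma_{xyv_j}\cdot b|\leq|s(x,y,v_j)|+CS\leq CS\qquad\mbox{for all }j .
\end{equation*}
By \eqref{eq:Qb}, with $e$ the direction of $y-x$, this gives $|\beta(x,y,v_1)|\leq CS$. The same
argument applies to the sides $yz$ and $zx$. Then \eqref{eq:cone} gives $|\beta(t)|\leq CS$.
Averaging over the $v_j$ yields $|\beta(t)|\leq C\cA s(t)$, and by \eqref{eq:A-bounded}
\begin{equation}
\label{eq:start}
\|\beta_\tau\|\leq C\|s\| .
\end{equation}

\emph{Step 2: increasing the size.} Let $\tau\leq\sigma<1$, put
$\sigma'=\min\{\frac32\sigma,1\}$, and let $t=\{x,y,z\}\in\cT(\sigma')$. For each side of $t$,
with midpoint $p$, consider the closed ball of centre $p$ and radius $\sigma'h(p)/20$. Call these
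balls $B_{xy}$, $B_{yz}$, $B_{zx}$. For small $\rho$, three distinct vertices near $t$ with
mutual distances at most $0.61\,\sigma'h_t$ form a triangle of $\cT(\sigma)$. Triples with a
repeated vertex contribute zero in what follows.

If $v,v'\in B_{xy}$, then $xyv$ and $xyv'$ are triangles, and $xvv'$ and $yvv'$ belong to
$\cT(\sigma)$. We apply Lemma~\ref{lem:riemann}(ii) to $b=\beta(x,y,v)$ and use \eqref{eq:apex}:
\begin{equation}
\label{eq:thin}
|\beta(x,y,v)|\leq C\sum_{v'\in B_{xy}}m_{v'}
\Big(|s(x,y,v')|+|\beta_\sigma(x,v,v')|+|\beta_\sigma(y,v,v')|\Big).
\end{equation}
The same holds for the other two sides. For vertices $v_1\in B_{xy}$, $v_2\in B_{yz}$ and
$v_3\in B_{zx}$ we have
\begin{equation*}
\begin{split}
\beta(x,y,z)={}&\beta(x,y,v_1)+\beta(y,z,v_2)+\beta(z,x,v_3)\\
&+\beta(v_1,y,v_2)+\beta(v_2,z,v_3)+\beta(v_3,x,v_1)+\beta(v_1,v_2,v_3).
\end{split}
\end{equation*}
The first three terms are estimated by \eqref{eq:thin}. The last four triples have diameter at
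most $0.61\,\sigma'h_t$, so they belong to $\cT(\sigma)$. Averaging over $v_1,v_2,v_3$ gives
$|\beta(t)|\leq C\cA s(t)+C\cA\beta_\sigma(t)$. By \eqref{eq:A-bounded},
\begin{equation*}
\|\beta_{\sigma'}\|\leq C\|s\|+C\|\beta_\sigma\| .
\end{equation*}
Starting from \eqref{eq:start}, we reach $\sigma'=1$ in a number of steps which depends only on
$\tau$.
\end{proof}

\section{Proof of Theorem A}
\label{sec:proofA}

We first show that the trial weights almost annihilate every $s$. For this we approximate the
cochain by a smooth differential form, which can be paired with $Du$.

\begin{lemma}[The trial weights are almost balanced]
\label{lem:almost}
Every cochain satisfies
\begin{equation*}
\Big|\sum_t\theta^0_t\,s(t)\Big|\leq o(1)\,\|\beta\| ,
\end{equation*}
where $o(1)$ does not depend on the cochain.
\end{lemma}

\begin{proof}
\emph{Step 1: a Whitney form.} Fix a nonnegative, nonzero $\zeta\in C_c^\infty(B_{1/100})$. For
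$z\in P$ put
\begin{equation*}
\phi_z(p)=\frac{m_z\,\zeta\big((p-z)/h(z)\big)}{\sum_{z'}m_{z'}\,\zeta\big((p-z')/h(z')\big)} .
\end{equation*}
The denominator is a Riemann sum, equal to $\int\zeta+o(1)$. So $(\phi_z)$ is a smooth partition
of unity on $\Omega$, and
\begin{equation}
\label{eq:phi}
|D^k\phi_z|\leq C\,m_z\,h(z)^{-k},\qquad k=0,1,2 .
\end{equation}
Distinct vertices whose functions have intersecting supports form an edge. We may therefore
define
\begin{equation*}
\begin{gathered}
\omega=\sum_{z,z'}\alpha(z,z')\,\phi_z\,d\phi_{z'},\qquad W(x)=\sum_z\phi_z(x)\,\alpha(z,x),\\
E(x,y)=\alpha(x,y)-\int_{[x,y]}\omega-W(y)+W(x).
\end{gathered}
\end{equation*}
Here $\omega$ is a smooth $\R^3$-valued $1$-form with compact support in $\Omega$, and $E$ is a
cochain. Let $M$ be the matrix field whose $k$-th row is the curl of the $k$-th component of
$\omega$. By Stokes' theorem,
\begin{equation}
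\label{eq:split}
\beta(t)=\delta E(t)+\int_TM\nu_t\,d\Ha^2
\end{equation}
for every oriented triangle.

\emph{Step 2: $E$ and $M$ are controlled by $\beta$.} Suppose for a moment that
$\alpha(z,z')=f(z')-f(z)$, and put $\bar f=\sum f(z)\phi_z$. Then $\omega=d\bar f$ and
$W=f-\bar f$, so that $E=0$ and $M=0$. Thus $E$ and $M$ do not change if such a difference is
subtracted from $\alpha$.

Let $X=\{x,y\}$ be an edge. The value $E(x,y)$ involves only vertices within distance $0.52\,h_X$
of its midpoint. Let $v$ be a vertex within distance $h_X/100$ of the midpoint. Then
$f=\alpha(v,\cdot)$ is defined at all the vertices involved, and
\begin{equation*}
\alpha(z,z')-f(z')+f(z)=\beta(v,z,z').
\end{equation*}
We may therefore compute $E(x,y)$ with $\beta(v,\cdot,\cdot)$ in place of $\alpha$. By
\eqref{eq:phi},
\begin{equation*}
\begin{split}
|E(x,y)|\leq{}&|\beta(v,x,y)|+C\sum_zm_z\big(|\beta(v,z,x)|+|\beta(v,z,y)|\big)\\
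&+C\sum_{z,z'}m_zm_{z'}|\beta(v,z,z')| ,
\end{split}
\end{equation*}
where only triangles near $X$ occur. In the same way, on the support of $\phi_x$ we have
$d\omega=\sum\beta(v,z,z')\,d\phi_z\wedge d\phi_{z'}$ for every vertex $v$ within distance
$h(x)/100$ of $x$. Averaging over $v$ in both cases, we obtain
\begin{align}
|E(x,y)|&\leq C\cA\beta(\{x,y\}),\label{eq:E}\\
h(x)^2|M|+h(x)^3|DM|&\leq C\cA\beta(\{x\})\qquad\mbox{on }\operatorname{supp}\phi_x .\label{eq:M}
\end{align}

\emph{Step 3: conclusion.} By \eqref{eq:split},
\begin{equation*}
\sum_t\theta_t^0s(t)=\sum_{\{x,y\}}E(x,y)\cdot\sum_z\theta^0_{xyz}\gamma_{xyz}
+\sum_x\int\phi_xM:d\Sigma .
\end{equation*}
The first sum has modulus at most $o(1)\|\beta\|$, by Lemma~\ref{lem:riemann}(iii), \eqref{eq:E}
and \eqref{eq:A-bounded}. To each term of the second we apply Lemma~\ref{lem:riemann}(iv), with
$p=x$. By \eqref{eq:phi}, \eqref{eq:M} and \eqref{eq:A-bounded},
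\begin{equation*}
\Big|\sum_x\int\phi_xM:d\Sigma-\frac{c_0}\rho\int_\Omega M:Du\,dx\Big|
\leq o(1)\sum_xm_x\,w(x)\,\cA\beta(\{x\})\leq o(1)\|\beta\| .
\end{equation*}
Finally $\int_\Omega M:Du\,dx=0$, because the rows of $M$ have compact support and zero
divergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
The function $A$ is bounded above and away from zero. So Proposition~\ref{prop:rigidity} and
Lemma~\ref{lem:almost} give
\begin{equation*}
\Big|\sum_t\theta^0_ts(t)\Big|\leq\eta\sum_t\theta^0_t|s(t)|\qquad\mbox{for every cochain},
\end{equation*}
with $\eta=\eta(\rho)\to0$. The functions $s$ form a linear subspace of $\ell^1(\theta^0)$. By
the Hahn--Banach theorem there are numbers $\kappa_t$, with $|\kappa_t|\leq\eta$, such that
$\sum\theta^0_ts(t)=\sum\theta_t^0\kappa_ts(t)$ on this subspace. Put
$\hat\theta_t=(1-\kappa_t)\theta^0_t$. Then
\begin{equation}
\label{eq:close}
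|\hat\theta_t-\theta^0_t|\leq\eta\,\theta^0_t\leq\tfrac12\theta_t^0
\end{equation}
for small $\rho$, and $\sum\hat\theta_ts(t)=0$ for every cochain. For a cochain supported on a
single edge $xy$, this identity reads $\alpha(x,y)\cdot\sum_z\hat\theta_{xyz}\gamma_{xyz}=0$. So
the weights $\hat\theta_t$ are positive and balanced. We let $V_\rho$ have the weights
$\theta_t=\rho\,\hat\theta_t/c_0$.

To prove (i), let $\psi$ be a smooth matrix field with compact support in $\Omega$. We write
$\psi=\sum_x\phi_x\psi$ and use Lemma~\ref{lem:riemann}(iv). Since
$\rho\,m_xh(x)^2w(x)=|I_x|\,|Du(x)|$, the errors add up to $o(1)$, and
$\frac\rho{c_0}\int\psi:d\Sigma\to\int\psi:Du\,dx$. Taking multiples of the identity for $\psi$
and using \eqref{eq:trace}, we see that the measures $\rho\Sigma$ have locally bounded total
variation. Now (i) follows from \eqref{eq:close}.

In (ii), $\rho$ is fixed and the constants may depend on it. The triangles which meet $B^p$ have
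diameter at most $2\rho\,\ell(p)$ and lie in $B_{3\ell(p)/4}(p)$. This ball contains a bounded
number of vertices. On it $w$ is comparable to $w(p)$, by \eqref{eq:hyp-u}, so the bounds on
$\theta_t$ follow from \eqref{eq:trial} and \eqref{eq:close}. The lower bound on the mass follows
from \eqref{eq:trace}, \eqref{eq:close} and Lemma~\ref{lem:riemann}(iv), applied to a bump
function times the identity.
\end{proof}

\section{Infinite density: proof of Theorems B and C}
\label{sec:density}

Fix an integer $J\geq2$ so large that Lemma~\ref{lem:field} applies with $\eps=1/J$. Let
$Z\subset B_1$ be a nonempty compact set of upper Minkowski dimension less than $\eps$, and let
$\mu$ be a nonzero finite positive measure on $Z$. We take
\begin{equation*}
\Omega=\R^3\setminus Z,\qquad u(x)=\int u_\eps(x-y)\,d\mu(y).
\end{equation*}
The convex hull of $Du_\eps(\Sp)$ is a compact subset of $\inte\cK$, and it does not contain $0$
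by \eqref{eq:trace}. The matrix $Du(x)$ is an element of this hull multiplied by
$\int|x-y|^{-1-\eps}d\mu(y)$. Hence
\begin{equation}
\label{eq:Du}
C^{-1}|Du(x)|\leq\int|x-y|^{-1-\eps}\,d\mu(y)\leq C|Du(x)| .
\end{equation}
Since $|D^2u_\eps(x)|\leq C|x|^{-2-\eps}$, the field $u$ satisfies \eqref{eq:hyp-u}.

\begin{lemma}[Calibration across $Z$]
\label{lem:calibration}
Let $V$ be a polyhedral varifold in $\Omega$ which satisfies the bounds of
Theorem~\ref{thm:realization}(ii) for this $u$, and which is balanced for some $F'\in\cE$. Then
\begin{equation}
\label{eq:mass}
C^{-1}\int_{B_{r/2}(y)}|Du|\,dx\leq\|V\|(B_r(y))\leq C\int_{B_{2r}(y)}|Du|\,dx
\qquad\mbox{for }y\in Z,\ r>0 ,
\end{equation}
and the restriction of $V$ to $B_1$ is $F'$-minimizing in $B_1$.
\end{lemma}

\begin{proof}
\emph{Step 1: the mass.} The hypotheses show that $\ell(p)^{-3}\|V\|(B^p)$ is comparable to
$|Du(p)|$. For each $x\in\Omega$, the integral of $\ell(p)^{-3}$ over $\{p:x\in B^p\}$ lies
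between two positive absolute constants. If $p\in B_{r/2}(y)$, then $B^p\subset B_r(y)$. If $B^p$
meets $B_r(y)$, then $p\in B_{2r}(y)$. Integrating in $p$ and using Fubini's theorem gives
\eqref{eq:mass}. By \eqref{eq:Du}, $V$ has finite mass on bounded sets.

\emph{Step 2: calibrating each triangle.} Let $\Phi$ be a Lipschitz competitor, extended by the
identity to $\R^3$, and put $\gamma'=\nabla F'$. For every edge define
\begin{equation*}
\alpha(x,y)=\frac12\int_{[x,y]}\big(\Phi\times d\Phi-p\times dp\big),
\end{equation*}
where $p$ is the position vector. Then $|\alpha(x,y)|\leq C|x-y|$, and $\alpha$ vanishes on edges
which do not meet $B_1$. Convexity and homogeneity give $F'(\xi)\geq\gamma'_t\cdot\xi$ for all
$\xi$, with equality at $\xi=\nu_t$. In oriented orthonormal coordinates on $T$, Stokes' theorem
therefore yields
\begin{equation}
\label{eq:calibration}
\int_T\big(F'(\partial_1\Phi\times\partial_2\Phi)-F'(\nu_t)\big)\,d\Ha^2
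\geq\gamma'_t\cdot\int_T\big(\partial_1\Phi\times\partial_2\Phi-\nu_t\big)\,d\Ha^2
=\gamma_t'\cdot\delta\alpha(t).
\end{equation}

\emph{Step 3: summation.} Multiply \eqref{eq:calibration} by $\theta_t$ and sum over the
triangles which have a vertex in $\{\ell\geq r\}$. Only finitely many terms are nonzero. As
$r\to0$, the left side tends to $\mathbf F'(\Phi_\#V)-\mathbf F'(V)$, computed in $B_1$, by Step 1.

On the right side, every edge with an endpoint in $\{\ell\geq r\}$ appears with all its
triangles, so it contributes zero by \eqref{eq:balanced}. The other edges belong to triangles $T$
which contain a point $x_t$ with $\ell(x_t)=r$. Such a triangle meets $B^p$ for every
$p\in B_{r/4}(x_t)$. Hence
\begin{equation*}
\theta_t\diam T\leq\frac Cr\int_{B_{r/4}(x_t)}|Du|\,dx ,
\end{equation*}
and the balls $B_{r/4}(x_t)$ have bounded overlap. The right side thus has modulus at most
$Cr^{-1}\int_{\{\ell<2r\}}|Du|\,dx$.

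For every measurable set $G$ and every $y$ we have
$\int_G|x-y|^{-1-\eps}dx\leq C|G|^{(2-\eps)/3}$. Moreover $|\{\ell<2r\}|\leq Cr^{3-\eps}$ for
$r\leq1$. By \eqref{eq:Du}, and since $\eps\leq\frac12$,
\begin{equation*}
\frac1r\int_{\{\ell<2r\}}|Du|\,dx\leq C\,r^{\frac{(3-\eps)(2-\eps)}3-1}\leq C\,r^{1/4}\longrightarrow0 .
\end{equation*}
It follows that $\mathbf F'(\Phi_\#V)\geq\mathbf F'(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Let $\mathcal U\subset\cE$ be open and nonempty. By Lemma~\ref{lem:generic} we may take
$F\in\mathcal U\cap\cG$. Let $Z=\{0\}$ and let $\mu$ be the unit mass at $0$, so that $u=u_\eps$.
Put $\lambda=2^J$, so that $\lambda^\eps=2$.

\emph{Step 1: a self-similar complex.} The dyadic decomposition of Section~\ref{sec:complex} is
invariant under $x\mapsto\lambda x$, and has finitely many orbits of cubes. We fix a small $\rho$
and choose $P$ invariant as well. There are then finitely many orbits of triangles, and
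\eqref{eq:trial} gives $\theta^0_{\lambda t}=\frac12\theta^0_t$.

We can also arrange that triangles in different orbits have non-parallel normals. Indeed, the
three vertices of a triangle belong to different orbits of points, and these three orbits
determine the orbit of the triangle. So, given two triangles in different orbits, one of them has
a vertex which can be moved, with its whole orbit, without moving the remaining vertices of
either. Being non-parallel is therefore a nontrivial polynomial condition on the finitely many
representatives of $P$, and it holds for almost every choice of them.

\emph{Step 2: self-similar weights.} Let $\mathcal W$ be the set of balanced weights on this
complex with $|\theta_t-\theta^0_t|\leq\frac12\theta^0_t$ for all $t$. It is nonempty by
\eqref{eq:close}. It is convex, and it is compact in the product topology because each equation
in \eqref{eq:balanced} is a finite sum. The continuous affine map
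$(\theta_t)\mapsto(2\theta_{\lambda t})$ sends $\mathcal W$ into itself. By the Markov--Kakutani
theorem it has a fixed point. We obtain balanced weights with
\begin{equation}
\label{eq:selfsimilar}
\theta_{\lambda^{-k}t}=2^k\,\theta_t\qquad\mbox{for all }k\in\mathbb Z .
\end{equation}

\emph{Step 3: integer weights.} Let $t_1,\dots,t_K$ represent the orbits of triangles. Choose
smooth, even, $0$-homogeneous functions $\chi_i$ with disjoint supports on $\Sp$, such that
$\chi_i=1$ near $\pm\nu_{t_i}$. Choose positive rational numbers $\theta'_{t_i}$ close to
$\theta_{t_i}$, and extend them to all triangles by the rule \eqref{eq:selfsimilar}. Put
\begin{equation*}
F'=F\cdot\Big(1+\sum_{i=1}^K\Big(\frac{\theta_{t_i}}{\theta'_{t_i}}-1\Big)\chi_i\Big).
\end{equation*}
The functions $\chi_i$ were fixed before the rational numbers, so $F'\in\mathcal U$ if the
approximation is close enough. For every triangle we have
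$\theta'_t\,\nabla F'(\nu_t)=\theta_t\,\nabla F(\nu_t)$. Hence the weights $\theta'$ are balanced
for $F'$.

Each orbit has a largest triangle which meets $B_1$. We multiply all the weights by a common
denominator of the weights of these $K$ triangles. By \eqref{eq:selfsimilar}, every triangle which
meets $B_1$ now has integer weight. Let $V$ be the resulting integral varifold in $B_1$.

The weights are comparable to $\theta^0_t$, so the bounds of Theorem~\ref{thm:realization}(ii)
hold. By Lemma~\ref{lem:calibration}, $V$ is $F'$-minimizing. By \eqref{eq:Du} and
\eqref{eq:mass}, $\|V\|(B_r)$ is comparable to $\int_{B_r}|x|^{-1-\eps}dx$, that is, to
$r^{2-\eps}$. The theorem holds with the integrand $F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Choose $\kappa<\eps$ larger than the upper Minkowski dimension of $Z$. For $j\geq0$ let $Z_j$ be
a maximal $2^{-j}$-separated subset of $Z$. Let $\mu$ be the sum over $j$ of the counting measures
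of the sets $Z_j$, multiplied by $2^{-j\kappa}$. It is finite, and
\begin{equation*}
\mu(B_r(y))\geq c\,r^\kappa\qquad\mbox{for }y\in Z,\ 0<r\leq2 .
\end{equation*}
Let $V$ be one of the varifolds given by Theorem~\ref{thm:realization} for the corresponding
field $u$. It is $F$-minimizing in $B_1$, by Lemma~\ref{lem:calibration}.

For $p\in B_1\setminus Z$, let $y\in Z$ be a nearest point. By \eqref{eq:Du},
\begin{equation*}
\ell(p)|Du(p)|\geq c\,\ell(p)^{-\eps}\mu\big(B_{\ell(p)}(y)\big)\geq c\,\ell(p)^{\kappa-\eps}\geq c .
\end{equation*}
So the weights of the triangles which meet $B_1$ have a positive lower bound. Multiplying $V$ by
a constant, we get $\theta\geq1$. Finally, for $y\in Z$ and small $r$, \eqref{eq:mass} and
\eqref{eq:Du} give
\begin{equation*}
\frac{\|V\|(B_r(y))}{r^2}\geq c\,r^{-\eps}\mu(B_r(y))\geq c\,r^{\kappa-\eps},
\end{equation*}
which tends to infinity as $r\to0$.
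\end{proof}

\end{document}
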